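\documentclass[11pt]{article}
\usepackage[textwidth=490pt,textheight=650pt,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\ee}{\mathsf e}
\newcommand{\tx}{^{(\xi)}}

\title{The fixed-length two-point function and the critical torus window\\
for self-avoiding walk in high dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We find the asymptotic behaviour of the number $c_n(x)$ of $n$-step self-avoiding walks from $0$ to $x$ on $\Z^d$, for every $d>4$, uniformly from fixed $x$ up to $|x|$ of order $n$. The result holds for both the strictly and the weakly self-avoiding walk. It refines the known estimates on the near-critical two-point function, and gives the asymptotic number of self-avoiding polygons. We apply it to a discrete torus, where we determine the susceptibility and the plateau throughout the critical window and prove that they have the conjectured universal profile.
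\end{abstract}

\section{Introduction and main result}

\subsection{Introduction}

For the weakly self-avoiding walk in dimensions $d>4$, Slade \cite{Slade} proved that the two-point function obeys
\begin{equation}\label{old}
 G_z(x)\le C\br x^{-(d-2)}e^{-c\,m(z)|x|},\qquad \br x=1\vee|x|,
\end{equation}
uniformly in $z<z_c$, with mass $m(z)\asymp(z_c-z)^{1/2}$ near the critical point $z_c$. He deduced that the torus two-point function has a plateau for $z$ up to the lower edge of the critical window. Liu \cite{Liu} extended both results to the strictly self-avoiding walk, and Duminil-Copin and Panis \cite{DP} found an approach to the weak model without the lace expansion. Recently, Liu and Slade \cite{LS} replaced \eqref{old}, for the strict model, by an asymptotic formula which is uniform near $z_c$ and exhibits the crossover from Ornstein--Zernike to critical decay.

These results concern a sum over walks of all lengths. Our main result, Theorem~\ref{thm:main}, gives the asymptotic behaviour of the individual terms. The sum can then be recovered, but the terms carry more information. In particular, they allow us to study the torus at and above $z_c$, where the susceptibility on $\Z^d$ is infinite. In Theorems~\ref{thm:torus}--\ref{thm:plateau} we prove in this way the conjecture of Michta, Park and Slade \cite{MPS} on the critical window, for the strict and weak models in dimensions $d>4$.

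\subsection{The model}

A walk $\omega$ is a finite sequence of nearest-neighbour steps in $\Z^d$, started at $0$ unless it is attached to another walk. Its length is $|\omega|$ and its displacement is $\Delta\omega$. For $\beta\in(0,1]$, let
\[
 K(\omega)=\prod_{0\le s<t\le|\omega|}\big(1-\beta\one\{\omega(s)=\omega(t)\}\big),\qquad
 c_n(x)=\sum_{|\omega|=n,\ \Delta\omega=x}K(\omega).
\]
We set $c_n=\sum_xc_n(x)$, $\mu=\lim c_n^{1/n}$, $z_c=1/\mu$, $G_z(x)=\sum_nc_n(x)z^n$ and $\chi(z)=\sum_nc_nz^n$. The following assumption is in force throughout:
\begin{equation}\label{ass}
 d>4,\quad\text{and either $\beta=1$ or $\beta$ is sufficiently small.}
\end{equation}
Then $\chi(z)\sim A(1-z/z_c)^{-1}$ as $z\uparrow z_c$, with $A\in(0,\infty)$ \cite{HS92a,Slade}. Constants may depend on $d$ and $\beta$. We write $n\lr x$ if $n+x_1+\dots+x_d$ is even; otherwise $c_n(x)=0$. Finally, let
\[
 \Lambda(h)=\lim_{n\to\infty}\frac1n\log\sum_x\mu^{-n}c_n(x)e^{h\cdot x},\qquad
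 I(v)=\sup_{h\in\R^d}\,[h\cdot v-\Lambda(h)].
\]
By submultiplicativity the limit exists and is an infimum. The function $\Lambda$ is even and convex, and $0\le\Lambda(h)\le|h|$.

\subsection{Main result}

\begin{theorem}\label{thm:main}
Assume \eqref{ass}.

\noindent{\rm(i)} For all $n\ge1$ and $x\in\Z^d$,
\[
 c_n(x)\le C\mu^nn^{-d/2}e^{-c|x|^2/n}.
\]
{\rm(ii)} There are $\delta>0$ and a positive continuous function $\mathcal A$ on $\{|v|\le\delta\}$ such that, for $n\ge1$, $|x|\le\delta n$ and $n\lr x$,
\begin{equation}\label{main}
 c_n(x)=\mathcal A(x/n)\,\mu^nn^{-d/2}e^{-nI(x/n)}\big[1+O(\br x^{-1/16})\big].
\end{equation}
For some $\sigma>0$, we have $I(v)\sim|v|^2/(2\sigma^2)$ as $v\to0$, and $\mathcal A(0)=2A(2\pi\sigma^2)^{-d/2}$.

\noindent{\rm(iii)} Exclude $x=0$ if $\beta=1$. There is a strictly positive function $\kappa(x)=1+O(\br x^{-1/16})$ such that, as $n\to\infty$, uniformly in $|x|\le\delta n$ with $n\lr x$,
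\[
 c_n(x)\sim\kappa(x)\,\mathcal A(x/n)\,\mu^nn^{-d/2}e^{-nI(x/n)}.
\]
\end{theorem}

The proof has three steps.
\begin{enumerate}
\item A space-time infrared bound controls high convolution powers of the two-point function, and submultiplicativity converts this into a bound on $c_n(x)$. A bootstrap extends the bound to all small exponential tilts.
\item Fourier analysis gives a local limit theorem for a high convolution power. We lower the power, one unit at a time, using an exact identity.
\item We extend the local limit theorem to walks with prescribed initial and final segments. This handles fixed $x$, and is also our tool on the torus.
\end{enumerate}

\begin{cor}\label{cor}
Let $z=z_ce^{-\lambda}$ with $\lambda\ge0$. Then $G_z(x)\le C\br x^{-(d-2)}e^{-c\sqrt\lambda|x|}$. There is a $\lambda_0>0$ such that, uniformly in $\lambda\in[0,\lambda_0]$ and $x\ne0$,
\begin{equation}\label{Gasy}
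 G_z(x)=\big[1+O(|x|^{-1/16})\big]\sum_{n\ge|x|/\delta,\ n\lr x}\mathcal A(x/n)\,n^{-d/2}e^{-n[\lambda+I(x/n)]}.
\end{equation}
For $\beta=1$, the number of $n$-step self-avoiding polygons, up to translation, is asymptotic to a positive multiple of $\mu^nn^{-1-d/2}$ as $n\to\infty$ through even integers.
\end{cor}

\subsection{Relation to earlier work}

The first bound of Corollary~\ref{cor} is \eqref{old}. Formula \eqref{Gasy} is a near-critical asymptotic formula of the same type as that of \cite{LS}, written as a sum over lengths rather than as a Brownian Green function. For fixed length, the following was known.
\begin{enumerate}
\item For $\beta=1$ and $d>4$, Hara and Slade \cite{HS92a} proved $c_n\sim A\mu^n$, convergence to Brownian motion, and a bound on $c_n(x)$ in an averaged sense. The bound $c_n(x)\le C\mu^nn^{-d/2}$ was known for large $d$ and for spread-out models, as was a locally averaged central limit theorem for spread-out models \cite{MS93,HS02}.
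\item For small $\beta$, Bolthausen and Ritzmann \cite{BR} obtained pointwise Gaussian estimates. These cover part (i), and the diffusive scale $|x|\asymp\sqrt n$ in part (ii), for that model.
\item In the ballistic phase, with a fixed nonzero tilt, a local limit theorem holds in all dimensions $d\ge2$ by work of Ioffe and Velenik \cite{IV}.
\end{enumerate}
Theorem~\ref{thm:main} joins the regimes of fixed, diffusive and ballistic $x$ in one formula. To our knowledge, for $\beta=1$ even part (i) and the diffusive local limit theorem are new in the full range $d>4$.

\subsection{The critical window on the torus}

Let $\T_r^d=(\Z/r\Z)^d$ with $r\ge3$, and let $V=r^d$. Torus points are represented in $[-\frac r2,\frac r2)^d$, and a superscript $\T$ indicates that walks are taken on the torus. To account for parity, let $\ee(n,x)=1$ if $r$ is odd and $\ee(n,x)=1+(-1)^{n+x_1+\dots+x_d}$ if $r$ is even.

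\begin{theorem}\label{thm:torus}
Assume \eqref{ass}. There is an $\alpha\in(0,\infty)$ such that, for every $t_0>0$, as $r\to\infty$ with $n\le t_0V^{1/2}$,
\begin{align}
 c_n^\T&=A\mu^n\big[e^{-\alpha n^2/V}+o(1)\big]&&\text{if $n\to\infty$,}\label{cT}\\
 c_n^\T(x)&=A\mu^nV^{-1}\big[\ee(n,x)e^{-\alpha n^2/V}+o(1)\big]&&\text{if $n/r^2\to\infty$ and $|x|\to\infty$.}\label{cTx}
\end{align}
\end{theorem}

The constant $\alpha$ is a second virial coefficient, defined in \eqref{alpha}. For small $\beta$, Michta and Slade \cite{MiS} proved $c_n^\T\sim A\mu^n$ when $1\ll n\ll V^{1/2}$, and left open the existence of the window.

\begin{theorem}\label{thm:plateau}
Assume \eqref{ass}, and let $f(s)=A\int_0^\infty e^{st-\alpha t^2}dt$. Let $z=z_c\exp(sV^{-1/2})$, where $s=s(r)$ is bounded above and $|s|=o(V^{1/2}r^{-2})$. Then, as $r\to\infty$, uniformly in $x\in\T_r^d$,
\[
 \chi^\T(z)\sim V^{1/2}f(s),\qquad G_z^\T(x)\sim G_{z_c}(x)+V^{-1/2}f(s).
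\]
\end{theorem}

A change of variables gives $f(s)=A\alpha^{-1/2}f_0(-s/\sqrt\alpha)$, where $f_0(s)=\int_0^\infty te^{-t^4/4-st^2/2}dt$. This is the profile of self-avoiding walk on the complete graph, conjectured for the torus in \cite{MPS,LPS}. At $z_c$, only a lower bound of order $V^{-1/2}$ for the plateau was available \cite{Slade,Liu}.

The conjecture is expected to hold for all $\beta\in(0,1]$, and we do not prove it for intermediate $\beta$. The restriction on $\beta$ is used only in Proposition~\ref{prop:known} and Lemma~\ref{lem:zero}. We do not treat $d=4$, nor the asymptotic behaviour above the window.

\section{Lace expansion}

\subsection{Known estimates}

Let $G=G_{z_c}$ and $H(x)=G(x)-\one\{x=0\}$, and write $\hat G_z(k)=\sum_xG_z(x)e^{ik\cdot x}$.

\begin{prop}\label{prop:known}
Under \eqref{ass}:
{\rm(a)} $\beta\|G\|_2\|H\|_2<1$;
{\rm(b)} $G(x)\asymp\br x^{-(d-2)}$;
{\rm(c)} $\chi(z)\sim A(1-z/z_c)^{-1}$;
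{\rm(d)} $|\hat G_z(k)|\le C|k|^{-2}$ for $k\in[-\pi,\pi]^d$, uniformly in $z<z_c$ near $z_c$.
\end{prop}

For $\beta=1$, (a) is the computer-assisted estimate $\|H\|_2^2(1+\|H\|_2^2)<1$ of Hara and Slade \cite{HS92a,HS92b}. Items (c) and (d) are in \cite{HS92a}, and (b) is in \cite{Hara08}. For small $\beta$, (b)--(d) can be found in \cite[Sections 1, 3 and 4]{Slade}. The upper bound in (b) is then uniform in $\beta$, which gives (a).

\subsection{Expansion with a prescribed past}

We use the inclusion--exclusion derivation of the Brydges--Spencer expansion \cite{BS,MS93}. We allow a prescribed past, as in Lawler's work on the infinite walk \cite{Lawler}.

Let $W(\omega)=z_c^{|\omega|}K(\omega)$ and $q_n(x)=z_c^nc_n(x)$. For concatenated walks, $W(\gamma\eta)=W(\gamma)W(\eta)Q(\gamma,\eta)$, where
\[
 Q(\gamma,\eta)=\prod_{0\le s<|\gamma|}\ \prod_{0<t\le|\eta|}\big(1-\beta\one\{\gamma(s)=\eta(t)\}\big)\le1
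\]
and $\eta$ starts at the end of $\gamma$. In particular, $q_{n+n'}\le q_n*q_{n'}$. We regard $q$ as a function of $(n,x)$. Convolution in $(n,x)$ is denoted by $\star$, and $\sum f$ is the sum of $f_n(x)$ over $(n,x)$. We write $\one_\eta$ for the unit mass at $(|\eta|,\Delta\eta)$, and $\emptyset$ for the zero-step walk. Define
\[
 q_n^\gamma(x)=\sum_{|\omega|=n,\ \Delta\omega=x}W(\omega)Q(\gamma,\omega).
\]
For $|\eta|\ge1$, let $M(\gamma,\eta)$ be the decrease in $Q(\gamma,\cdot)$ caused by the last step of $\eta$. Then
\begin{equation}\label{M}
 0\le M(\gamma,\eta)\le\beta\sum_{s<|\gamma|}\one\{\gamma(s)=\eta(|\eta|)\}.
\end{equation}
The telescoping sum $Q(\gamma,\omega)=1-\sum_{j\ge1}M(\gamma,\omega[0,j])$ gives
\begin{equation}\label{step}
 q^\gamma=q-\sum_{|\eta|\ge1}W(\eta)M(\gamma,\eta)\,\one_\eta\star q^\eta .
\end{equation}
For each $n$, iteration terminates and yields $q^\gamma=a^\gamma\star q$. Here, with $\eta_0=\gamma$,
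\[
 a^\gamma=\one_\emptyset+\sum_{N\ge1}(-1)^Na^{\gamma,N},\qquad
 a^{\gamma,N}=\sum_{|\eta_1|,\dots,|\eta_N|\ge1}\one_{\eta_1\cdots\eta_N}\prod_{i=1}^NW(\eta_i)M(\eta_{i-1},\eta_i).
\]
Let $\bar a^\gamma=\sum_{N\ge1}a^{\gamma,N}$. Conditioning on the first step $e$ gives
\begin{equation}\label{J}
 q=\one_\emptyset+J\star q,\qquad J=z_c\sum_{|e|=1}\one_e\star a^e .
\end{equation}
The function $J$ has the lattice symmetries. All these functions vanish unless $|x|\le n$ and $n\lr x$.

\subsection{Diagrammatic estimates}

For $\xi=(h,\lambda)$ with $|h|\le1$ and $\lambda\in[0,1]$, define the tilt $f_n\tx(x)=f_n(x)e^{h\cdot x-\lambda n}$. Let
\[
 G\tx=\sum_{n\ge0}q_n\tx,\qquad H\tx=\sum_{n\ge1}q_n\tx,\qquad\theta(\xi)=\beta\|G\tx\|_2\|H\tx\|_2 .
\]
By Proposition~\ref{prop:known}(a), we can fix $\theta_1\in(\theta(0),1)$.

\begin{lemma}\label{lem:diag}
Suppose that $\theta(\xi)\le\theta_1$, and let $f$ be $|J\tx|$ or $(\bar a^\gamma)\tx$ for a fixed $\gamma$. The following hold with constants independent of $\xi$.

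\noindent{\rm(i)} $\sum(n+|x|^3)f_n(x)\le C$.

\noindent{\rm(ii)} If $\|q_n\|_\infty\le Cn^{-d/2}$, then $f_n(x)\le n^{-d/2}(1+\lambda n)^{-2}b(x)$, where $b=b_\xi$ obeys $\|b\|_1\le C$.

\noindent{\rm(iii)} If in addition $\|q_n\tx\|_2\le Cn^{-d/4}$, then $\sum_{|x|>R}b(x)\le CR^{-1/4}$.
\end{lemma}

\begin{proof}
By \eqref{J}, it suffices to treat $\bar a^\gamma$. In $a^{\gamma,N}$, let $y_i$ be the endpoint of $\eta_i$, with $y_0=0$, and let $v_i=y_i-y_{i-1}$. By \eqref{M}, $y_1$ lies on $\gamma$, and for $1\le i<N$ the walk $\eta_i$ visits $y_{i+1}$ before its final time. We cut $\eta_i$ there and drop the interaction between the two parts. This bounds $a^{\gamma,N}$ by $\beta^N$ times a diagram with $2N-1$ lines. Without tilt, and after summation over their lengths, the lines are
\begin{equation}\label{lines}
 G(v_1+v_2),\ H(-v_2),\ G(v_2+v_3),\ H(-v_3),\ \dots,\ G(v_{N-1}+v_N),\ H(-v_N),\ H(v_N).
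\end{equation}
The variable $v_1$ takes at most $|\gamma|$ values, and each of $v_2,\dots,v_N$ occurs in three consecutive lines.

Choose any one line. The paths $y_0,y_2,\dots$ and $y_1,y_3,\dots$ use different lines, and both reach $y_N$ once we append the last line to the one ending at $y_{N-1}$. One of them therefore avoids the chosen line. We distribute $e^{h\cdot y_N}$ along that path, at the cost of a factor $e^{|\gamma|}$, and we distribute $e^{-\lambda n}$ over all lines. By reflection symmetry, a line without the spatial tilt has $\ell^2$ norm no larger than it has with the tilt.

Now delete the chosen line and pair the others consecutively in \eqref{lines}. The lines of the $j$th pair both contain $v_{j+1}$. We sum over these variables, starting next to the deleted line and moving outwards, and apply the Cauchy--Schwarz inequality to each pair. This bounds the sum by the product of the $\ell^2$ norms. Including $\beta^N$, the diagram with one line deleted thus has total sum at most $C\theta_1^{N-1}$. It remains to bound the chosen line, which has no spatial tilt, by a supremum. Powers of $N$ are harmless in the sum over $N$.

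For (i), the total length $n$ is the sum of the lengths of the lines, and $\sum_jjq_j(y)\le(G*G)(y)\le\|G\|_2^2$. Also, $|y_N|$ is at most $|\gamma|$ plus the sum of the displacements of the lines, and $|y|^3G(y)\le C$ because $d\ge5$.

For (ii), we choose a longest line. Its length $j\ge n/(2N)$ is determined by the other lengths, and
\[
 q_j(y)e^{-\lambda j}\le CN^{d/2+2}n^{-d/2}(1+\lambda n)^{-2}.
\]
We take $b(x)$ to be the sum of the remaining diagrams with $y_N=x$, weighted by $CN^{d/2+2}$.

For (iii), if $|y_N|>R\ge2|\gamma|$ then a line of the tilted path has displacement at least $\rho=R/(2N)$. With this restriction, its $\ell^2$ norm is at most $\sum_{j\ge\rho}\|q_j\tx\|_2\le C\rho^{-1/4}$. Since $\|H\tx\|_2\ge c$, we gain a factor $C(N/R)^{1/4}$.
\end{proof}

\section{The Gaussian upper bound}

\subsection{Space-time infrared bound}

For $|w|\le1$, let $F(w,k)=1-\sum J_n(x)w^ne^{ik\cdot x}$. Then $F(w,k)\hat G_{wz_c}(k)=1$ for $|w|<1$, and $F(-w,k+\vec\pi)=F(w,k)$ with $\vec\pi=(\pi,\dots,\pi)$. By Lemma~\ref{lem:diag}(i), $F$ and $\partial_wF$ are continuous up to $|w|=1$. For $w\in[0,1)$ the function $F$ is real and nonzero, hence positive. Proposition~\ref{prop:known}(c),(d) and symmetry therefore give, for some $\sigma>0$,
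\begin{equation}\label{mom}
 \sum J=1,\qquad\sum nJ=A^{-1},\qquad F(1,k)\ge c|k|^2,\qquad\sum(k\cdot x)^2J=A^{-1}\sigma^2|k|^2 .
\end{equation}

\begin{lemma}\label{lem:zero}
The only zeros of $F$ with $|w|\le1$ are $(1,0)$ and $(-1,\vec\pi)$, with $k$ taken modulo $2\pi$.
\end{lemma}

\begin{proof}
First let $\beta$ be small. The function $\Pi=J-z_c\sum_e\one_e$ consists of the usual lace expansion coefficients at $z_c$, and $\sum(n+|x|^2)|\Pi_n(x)|=O(\beta)$ by \cite[Section~3]{Slade}. By symmetry we may assume ${\rm Re}\,w\ge0$. With $\hat D(k)=d^{-1}\sum_j\cos k_j$,
\[
 F(w,k)=2dz_c\big(1-w\hat D(k)\big)+\sum\Pi_n(x)\big(1-w^n\cos(k\cdot x)\big).
\]
The first term has modulus at least $c(|1-w|+|k|^2)$, with $c$ independent of $\beta$. The second is $O(\beta)(|1-w|+|k|^2)$. This proves the claim.

For $\beta=1$, we use the partition of self-avoiding walks into shells from \cite{DGHM}. A shell with $j$ slots consists of $2^j$ walks with common endpoints. They are obtained by choosing independently, in each slot, one of two patterns whose lengths differ by $2$. By Kesten's pattern theorem \cite{Kesten}, only an exponentially small fraction of $n$-step walks have fewer than $cn$ slots.

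Suppose that $|w|=1$ and $w^2\ne1$, and let $t\in[\frac12,1)$. The contribution of a shell with $j$ slots to $\hat G_{twz_c}(k)$ is at most $\rho^j$ times its contribution to $\chi(tz_c)$ in modulus, where
\[
 \rho=\max_{t\in[1/2,1]}\frac{|1+t^2z_c^2w^2|}{1+t^2z_c^2}<1 .
\]
For each $j_0$, the shells with $j<j_0$ have finite total weight at $z_c$. Hence $|\hat G_{twz_c}(k)|=o(\chi(tz_c))=o((1-t)^{-1})$ as $t\uparrow1$. Since $F$ is Lipschitz in $w$, this is incompatible with $F(w,k)=0$. The cases $w=\pm1$ are covered by \eqref{mom}.
\end{proof}

Suppose that $\theta(\xi)\le\theta_1$, $\lambda\ge\Lambda(h)$ and $T_\xi=\sum nJ\tx\neq0$. For ${\rm Re}\,\zeta\ge0$, define
\[
 u=u_\xi=T_\xi^{-1}\sum xJ\tx,\qquad F_\xi(\zeta,k)=1-\sum J_n\tx(x)e^{-\zeta n+ik\cdot(x-nu)} .
\]
For $n\ge1$ and $n\lr x$, Fourier inversion gives
\begin{equation}\label{inv}
 \big((q\tx)^{\star p}\big)_n(x)=2\int_{\mathcal R}\frac{e^{\zeta n-ik\cdot(x-nu)}}{F_\xi(\zeta,k)^p}\frac{d\tau\,dk}{(2\pi)^{d+1}},\qquad\zeta=\frac1n+i\tau,
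\end{equation}
where $\mathcal R=\{(\tau,k):k\in[-\pi,\pi]^d,\ |\tau+k\cdot u|\le\pi/2\}$. Half a period suffices for $\tau$ because of parity. We consider the infrared bound
\begin{equation}\label{IR}
 |F_\xi(\zeta,k)|\ge c(|\zeta|+|k|^2)\quad\text{on}\quad\mathcal D=\{0\le{\rm Re}\,\zeta\le1,\ |{\rm Im}\,\zeta|\le2,\ k\in[-\pi,\pi]^d\}.
\end{equation}

The next lemma averages submultiplicativity over the cutting times. A related device was used by Hutchcroft \cite{Hutch}.

\begin{lemma}\label{lem:sup}
If \eqref{IR} holds and $|u|$ is small, then for $n\ge1$,
\begin{equation}\label{norms}
 \|q_n\tx\|_\infty\le Cn^{-d/2},\qquad\|q_n\tx\|_1\le C .
\end{equation}
\end{lemma}

\begin{proof}
We omit the tilt from the notation. For every decomposition $n=n_1+\dots+n_d$ we have $q_n\le q_{n_1}*\dots*q_{n_d}$. By \eqref{inv} with $p=d$,
\[
 \binom{n+d-1}{d-1}q_n(x)\le(q^{\star d})_n(x)\le C\int_{\R^{d+1}}\frac{d\tau\,dk}{(n^{-1}+|\tau|+|k|^2)^d}=Cn^{d-1-d/2}.
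\]
This proves the first bound. For the second, we average $2\|q_n\|_1^{1/2}\le\|q_j\|_1+\|q_{n-j}\|_1$ over $0\le j\le n$, and use $\sum_{j\le n}\|q_j\|_1\le e/F_\xi(1/n,0)\le Cn$.
\end{proof}

At $\xi=0$ we have $u=0$, and $F_0(\zeta,k)=F(1,k)+(A^{-1}+o(1))\zeta$ as $(\zeta,k)\to0$. Since ${\rm Re}\,\zeta\ge0$, this and \eqref{mom} give \eqref{IR} near the origin. Lemma~\ref{lem:zero} and compactness give it on the rest of $\mathcal D$. Thus \eqref{norms} holds for $\xi=0$, and Lemma~\ref{lem:diag}(ii) is now available.

\subsection{The tilted model}

We now bootstrap in the tilt, following the strategy of \cite{Hara90,HS92a,Slade}. Tilts in all directions are also central to \cite{LS}. Let
\[
 \mathcal V=\{\xi:|h|<\delta_0,\ \Lambda(h)\le\lambda<\delta_0\},\qquad
 \Sigma_\xi=T_\xi^{-1}\sum(x-nu)(x-nu)^{\sf T}J_n\tx(x).
\]

\begin{prop}\label{prop:tilt}
Let $\delta_0$ be small. Uniformly in $\xi\in\mathcal V$, we have $\theta(\xi)\le\theta_1$, the bounds \eqref{IR}--\eqref{norms}, and
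\begin{equation}\label{Taylor}
 F_\xi(\zeta,k)=F_\xi(0,0)+T_\xi\big(\zeta+\tfrac12k\cdot\Sigma_\xi k\big)+O(|\zeta|^{5/4}+|k|^3).
\end{equation}
The functions $T_\xi,u_\xi,\Sigma_\xi$ are continuous on $\mathcal V$, with values $A^{-1},0,\sigma^2{\rm Id}$ at $\xi=0$. For $|h|<\delta_0$ the function $\Lambda$ is $C^2$, and at $\xi=(h,\Lambda(h))$,
\[
 F_\xi(0,0)=0,\qquad\nabla\Lambda(h)=u_\xi,\qquad\nabla^2\Lambda(h)=\Sigma_\xi .
\]
\end{prop}

\begin{proof}
We first consider small $\xi$ with $\lambda>\Lambda(h)$ which satisfy the hypothesis $\theta(\xi)\le\theta_1$. By Lemma~\ref{lem:diag}, $\sum(n^{5/4}+|x|^3)|J\tx|\le C$. Hence $\sum n|J\tx-J|\to0$ and $T_\xi\to A^{-1}$ as $\xi\to0$. By symmetry, $T_\xi u=\sum x\sinh(h\cdot x)J^{(0,\lambda)}$, so $|u|\le C|h|$.

Next, $F_\xi(0,0)=1/\sum q\tx$ is positive. With \eqref{mom} and $|\cosh t-1-\frac12t^2|\le|t|^3\cosh t$, this gives
\[
 0\le F_\xi(0,0)=1-\sum J^{(0,\lambda)}-\sum(\cosh(h\cdot x)-1)J^{(0,\lambda)}\le C\lambda-c|h|^2 .
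\]
Thus $|u|^2\le C|h|^2\le C\lambda$. By Lemma~\ref{lem:diag}(ii), it follows that
\begin{equation}\label{third}
 \sum|x-nu|^3|J_n\tx(x)|\le C+C|u|^3\sum_{n\ge1}n^{1/2}(1+\lambda n)^{-2}\le C .
\end{equation}
By uniform integrability, $\Sigma_\xi\to\sigma^2{\rm Id}$ as $\xi\to0$. For ${\rm Re}\,\zeta\ge0$ and real $t$,
\[
 e^{-\zeta n+it}=1-\zeta n+it-\tfrac12t^2+O(|\zeta n|^{5/4}+|t|^3).
\]
We take $t=k\cdot(x-nu)$ and sum against $J\tx$. The term linear in $t$ vanishes by the definition of $u$, and \eqref{third} gives \eqref{Taylor}.

The expansion \eqref{Taylor} implies \eqref{IR} in a fixed neighbourhood of the origin. On the rest of $\mathcal D$, \eqref{IR} follows from the uniform convergence $F_\xi\to F_0$. Lemma~\ref{lem:sup} then gives \eqref{norms}, and hence $\|q_n\tx\|_2\le Cn^{-d/4}$. This is summable, so by dominated convergence $\theta(\xi)\to\theta(0)$ as $\xi\to0$.

We have shown that, for small $\delta_0$, the inequality $\theta(\xi)\le\theta_1$ implies $\theta(\xi)<\theta_1$ on the convex set $\mathcal V\cap\{\lambda>\Lambda(h)\}$. On this set $\theta$ is continuous, and $\theta(0,\lambda)<\theta_1$. Therefore the hypothesis holds on the entire set.

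By monotone convergence the hypothesis also holds at $\lambda=\Lambda(h)$. The bounds extend to these points, and uniform integrability gives the asserted continuity. At $\lambda=\Lambda(h)$ we have $\|q_n\tx\|_1\ge1$ for every $n$. So $\sum q^{(h,\lambda)}\to\infty$ as $\lambda\downarrow\Lambda(h)$, which gives $F_\xi(0,0)=0$.

Finally, $\xi\mapsto\sum J\tx$ equals $1$ on the graph of $\Lambda$, and has continuous gradient $T_\xi(u_\xi,-1)$ on the convex set $\mathcal V$. The mean value theorem on chords of the graph gives $\nabla\Lambda=u$. Near any $h\ne0$, $\lambda$ is bounded below, so $\sum(n^3+|x|^3)|J\tx|$ is bounded by Lemma~\ref{lem:diag}. We may then differentiate $\sum(x-nu)J\tx=0$ along the graph, and obtain $\nabla^2\Lambda=\Sigma$. By continuity of $u$ and $\Sigma$, this extends to $h=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Let $n=n_1+\dots+n_j\ge1$ and $\xi=(h,\Lambda(h))$. We bound a longest factor of $q_{n_1}\tx*\dots*q_{n_j}\tx$ in $\ell^\infty$, and the others in $\ell^1$. Since $\Lambda(h)\le C|h|^2$, this gives
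\[
 (q_{n_1}*\dots*q_{n_j})(x)\le C_jn^{-d/2}e^{Cn|h|^2-h\cdot x}.
\]
For $|x|\le n$, take $h$ to be a small multiple of $x/n$. We obtain, for all $n\ge0$ and $x$,
\begin{equation}\label{gauss}
 (q_{n_1}*\dots*q_{n_j})(x)\le C_j\mathfrak g_n(x),\qquad\mathfrak g_n(x)=(1+n)^{-d/2}e^{-c|x|^2/(1+n)} .
\end{equation}
The case $j=1$ is part (i).
\end{proof}

\section{Completion of the proof of Theorem~\ref{thm:main}}

\subsection{The local limit theorem}

Let $\xi=(h,\Lambda(h))$ with $|h|<\delta_0$, and let $g_n$ be the Gaussian density with mean $nu_\xi$ and covariance $n\Sigma_\xi$.

\begin{prop}\label{prop:llt}
Uniformly in $h$, $n\ge1$ and $|x|\le n$ with $n\lr x$,
\[
 q_n\tx(x)=2T_\xi^{-1}g_n(x)+O(n^{-d/2}\br x^{-1/16}).
\]
\end{prop}

\begin{proof}
We omit $\xi$ from the notation, so that $q$, $J$ and $G$ are tilted. By \eqref{norms},
\begin{equation}\label{qp}
 \|(q^{\star p})_n\|_\infty\le C_p(1+n)^{p-1-d/2}.
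\end{equation}
We prove by downward induction on $p=d,\dots,2$ that, for all $x$ with $n\lr x$,
\begin{equation}\label{ind}
 (q^{\star p})_n(x)=\frac{2n^{p-1}}{T^p(p-1)!}\big[g_n(x)+O(n^{-d/2-1/16})\big].
\end{equation}

For $p=d$, we replace $F_\xi$ in \eqref{inv} by $F_*=T(\zeta+\frac12k\cdot\Sigma k)$. By \eqref{IR} and \eqref{Taylor},
\[
 |F_\xi^{-p}-F_*^{-p}|\le C(|\zeta|+|k|^2)^{-p+1/4},
\]
so the replacement costs $O(n^{p-1-d/2-1/4})$. Extending the integral to $\R^{d+1}$ costs $O(1)$, which is smaller. For $y\ge0$, we have $\frac1{2\pi}\int e^{\zeta n}(\zeta+y)^{-p}d\tau=n^{p-1}e^{-yn}/(p-1)!$. The remaining integral over $k$ is Gaussian, and gives \eqref{ind}.

To lower $p$, we differentiate the renewal equation, a familiar device in renewal theory (see, e.g., \cite{CNW}). Multiplication by $n$ is a derivation for $\star$, so \eqref{J} implies
\begin{equation}\label{desc}
 n\,(q^{\star p})_n(x)=p\sum_{j,y}jJ_j(y)\,(q^{\star(p+1)})_{n-j}(x-y).
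\end{equation}
Let $p\ge1$, assume \eqref{ind} for $p+1$, and take $n$ large. Recall that $\sum jJ_j=T$ and $j\|J_j\|_1\le Cj^{1-d/2}$.

For $j\le n^{1/8}$ we have $|y|\le j$, and hence $(n-j)^pg_{n-j}(x-y)=n^p[g_n(x)+O(n^{-d/2-3/8})]$. Also, $\sum_{j>n^{1/8}}j\|J_j\|_1\le Cn^{-1/16}$. With \eqref{qp}, it follows that the terms $j\le n/2$ contribute $n$ times the right-hand side of \eqref{ind}.

If $p\ge2$, the terms $j>n/2$ contribute at most
\[
 Cn^{1-d/2}\sum_{i\le n}(1+i)^{p-5/2}\le Cn^{p-d/2-1/2},
\]
and this advances the induction. If $p=1$, they contribute at most $Cn^{1-d/2}(b*G*G)(x)$, with $b$ from Lemma~\ref{lem:diag}. By \eqref{qp}, $(G*G)(y)\le C\sum_{i\ge|y|}(1+i)^{-3/2}\le C\br y^{-1/2}$. Lemma~\ref{lem:diag}(iii) then gives $(b*G*G)(x)\le C\br x^{-1/4}$. Division of \eqref{desc} by $n$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Since $\nabla^2\Lambda(0)=\sigma^2{\rm Id}$, each small $v$ equals $\nabla\Lambda(h)$ for a small $h$ depending continuously on $v$. By convexity, $I(v)=h\cdot v-\Lambda(h)$, and so $I(v)\sim|v|^2/(2\sigma^2)$. For $v=x/n$ we have $q_n(x)=e^{-nI(v)}q_n\tx(x)$, and $x$ is the mean of $g_n$. Proposition~\ref{prop:llt} gives \eqref{main}, with
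\[
 \mathcal A(v)=2T_\xi^{-1}(2\pi)^{-d/2}(\det\Sigma_\xi)^{-1/2}.\qedhere
\]
\end{proof}

\subsection{Prescribed past and future}

From now on there is no tilt. Proposition~\ref{prop:llt} and \eqref{gauss} imply that $\|q_n\|_1\to A$. Let $\psi(\gamma)=\sum a^\gamma$. Since $q^\gamma=a^\gamma\star q$, dominated convergence gives
\begin{equation}\label{psi}
 \|q_n^\gamma\|_1\to A\psi(\gamma).
\end{equation}
In particular, $\psi(\gamma)\in[0,1]$ and $\psi(\emptyset)=1$. Let $\gamma^*$ be the walk with the steps of $\gamma$ in reverse order, and let $\psi^*(\gamma)=\psi(\gamma^*)$. Define
\[
 q_n^{\gamma,\gamma'}(x)=\sum_{|\eta|=n,\ \Delta\eta=x}W(\eta)Q(\gamma,\eta)Q(\eta,\gamma').
\]

\begin{lemma}\label{lem:bc}
Fix walks $\gamma,\gamma'$ of positive weight. As $n$ and $|x|$ both tend to infinity with $n\lr x$,
\[
 q_n^{\gamma,\gamma'}(x)=2A\psi(\gamma)\psi^*(\gamma')g_n(x)+o(n^{-d/2}).
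\]
\end{lemma}

\begin{proof}
Let $R=|\gamma'|$. Define $\tilde q^\gamma$ in the same way as $q^\gamma$, but summing only over walks whose last $R$ steps form $\gamma'$. The derivation of \eqref{step} applies to $\tilde q$, except for the terms in which fewer than $R$ steps remain after $\eta$. Those terms are bounded by $a^{\gamma,1}\star q^{<R}$, where $q^{<R}_n=q_n\one\{n<R\}$. Iteration gives
\[
 |\tilde q^\gamma-a^\gamma\star\tilde q^\emptyset|\le\bar a^\gamma\star q^{<R}.
\]
By Lemma~\ref{lem:diag}(ii), the right-hand side is at most $Cn^{-d/2}(b*G)(x)=o(n^{-d/2})$.

By reversal, $\tilde q^\emptyset=W(\gamma')\one_{\gamma'}\star a^{(\gamma')^*}\star q$. If $|x|>|\gamma|+R$, then $\gamma$ and $\gamma'$ cannot meet, so $\tilde q^\gamma_{n+R}(x+\Delta\gamma')=W(\gamma')q_n^{\gamma,\gamma'}(x)$. Therefore
\[
 q_n^{\gamma,\gamma'}(x)=(a\star q)_n(x)+o(n^{-d/2}),\qquad a=a^\gamma\star a^{(\gamma')^*}.
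\]
Here $\sum a=\psi(\gamma)\psi^*(\gamma')$, and $|a_j(y)|\le(1+j)^{-d/2}b'(y)$ for some $b'\in\ell^1$. In $\sum_{j,y}a_j(y)q_{n-j}(x-y)$, the terms $j\le n/2$ give the desired limit, by Proposition~\ref{prop:llt} and dominated convergence. The other terms sum to at most $Cn^{-d/2}(b'*G)(x)=o(n^{-d/2})$.
\end{proof}

\subsection{Fixed endpoint}

For a walk $\gamma$ with at least $R$ steps, let $\gamma_-$ and $\gamma_+$ consist of its first and last $R$ steps.

\begin{proof}[Proof of Theorem~\ref{thm:main}(iii)]
By part (ii), it suffices to show for fixed $x$ that $n^{d/2}q_n(x)$ has a positive limit along $n\lr x$. This limit defines $\kappa(x)\mathcal A(0)$.

\emph{Existence.} Fix $L\ge R$, and write a walk to $x$ as $\gamma\eta\gamma'$ with $|\gamma|=|\gamma'|=L$. The interaction $Z(\gamma,\gamma')\in[0,1]$ between $\gamma$ and $\gamma'$ does not depend on $\eta$ or $n$. We replace $Q(\gamma,\eta)Q(\eta,\gamma')$ by $Q(\gamma_+,\eta)Q(\eta,\gamma'_-)$. Each omitted pair of times $s<t$ straddles a junction, and $j=t-s$ obeys $R\le j\le n-R$. There are at most $C\min(j,n-j)$ such pairs for each $j$. By \eqref{gauss}, the weight of walks with $\omega(s)=\omega(t)$ is at most $Cj^{-d/2}(n-j)^{-d/2}$. Hence
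\[
 q_n(x)=\sum_{\gamma,\gamma'}W(\gamma)W(\gamma')Z(\gamma,\gamma')\,q_{n-2L}^{\gamma_+,\gamma'_-}(x-\Delta\gamma-\Delta\gamma')+O(n^{-d/2}R^{-1/2}).
\]
By Lemma~\ref{lem:bc}, the upper and lower limits of $n^{d/2}q_n(x)$ differ by at most $(q_L*q_L*\varepsilon_R)(x)+CR^{-1/2}$, where $\varepsilon_R$ is bounded and vanishes at infinity. We let $L\to\infty$ and then $R\to\infty$, and conclude that the limit exists.

\emph{Positivity.} Let $\ell_R$ consist of $R$ steps in direction $-e_1$. We claim that $\inf_R\psi(\ell_R)>0$. By \eqref{gauss}, the $n$-step walks which visit $\Z e_1$ after time $S$ have weight at most $C\sum_{j>S}j^{-(d-1)/2}$. This is at most $\frac12$ for large $S$. We cut each remaining walk at its last visit to $\Z e_1$, and use $\|q_n\|_1\ge1$ to get
\[
 \tfrac12\le\sum_{j\le S}\|q_j\|_1\|q_{n-j}^{\ell_R}\|_1 .
\]
The claim follows from \eqref{psi}.

By symmetry we may assume that $x_1>0$, or that $x=0$ and $\beta<1$. We keep only the term $\gamma=\gamma'=\ell_L$ in the above decomposition. For this term $Z>0$, and $\Delta\eta=x+2Le_1$. A vertex of $\gamma$ or $\gamma'$ at distance $i$ from its junction is at distance at least $i$ from both ends of $\eta$. By \eqref{gauss} and Proposition~\ref{prop:known}(b), the walks $\eta$ which visit that vertex have weight at most $Cn^{-d/2}i^{-(d-2)}$. Truncation to $\gamma_+,\gamma'_-$ thus costs $Cn^{-d/2}R^{3-d}$, and Lemma~\ref{lem:bc} gives
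\[
 \lim_nn^{d/2}q_n(x)\ge z_c^{2L}Z\big[\mathcal A(0)\psi(\ell_R)^2-\varepsilon_R(x+2Le_1)-CR^{3-d}\big].
\]
This is positive if we choose first $R$ and then $L$ large.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
For the upper bound, sum Theorem~\ref{thm:main}(i) using $\lambda n+c|x|^2/(2n)\ge\sqrt{2c\lambda}\,|x|$. For \eqref{Gasy}, the terms $n<|x|/\delta$ of $G_z(x)$ sum to at most $C|x|e^{-c\delta|x|}$. For $\delta'<\delta$, a single term of \eqref{Gasy} with $n$ near $|x|/\delta'$ is at least $c'|x|^{-d/2}e^{-(\lambda_0/\delta'+C\delta')|x|}$. If first $\delta'$ and then $\lambda_0$ are small, the omitted terms are exponentially smaller than this, and \eqref{main} gives \eqref{Gasy}. Finally, the number of polygons is $d\,c_{n-1}(e_1)/n$, and part (iii) applies.
\end{proof}

\section{The critical window on the torus}

\subsection{Preliminary estimates}

As in \cite{Slade,MiS}, we lift torus walks to $\Z^d$. We write $\equiv$ for congruence modulo $r\Z^d$. A pair of times $s<t$ is an \emph{ordinary contact} if $\omega(s)=\omega(t)$. It is a \emph{wrapping contact} if $\omega(s)\equiv\omega(t)$ but $\omega(s)\ne\omega(t)$. Let $K^+(\omega)$ contain a factor $1-\beta$ for each wrapping contact. Then
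\[
 q_n^\T(x):=z_c^nc_n^\T(x)=\sum_{|\omega|=n,\ \Delta\omega\equiv x}W(\omega)K^+(\omega).
\]
Comparison with an integral shows that, for all $n\ge0$ and $x\in\T_r^d$,
\begin{equation}\label{wrap}
 \sum_{u\ne0}\mathfrak g_n(x+ru)\le CV^{-1},\qquad\sum_{i\ge0}(i+1)\mathfrak g_i(x)\le C\br x^{4-d}.
\end{equation}
In particular, $q_n^\T(x)\le C/V$ for $n\ge r^2$.

\begin{lemma}\label{lem:pairs}
Let $n\ge r^2$. Divide $[0,n]$ into $k$ intervals, and weight a walk by the product of the $W$-weights of its $k$ pieces. Let $E$ be a set of pairs of times. The $n$-step walks with $\Delta\omega\equiv x$ which have a wrapping contact in $E$, respectively an ordinary contact in $E$, have total weight at most
\[
 \frac{C_k}V\Big(\frac{|E|}V+\br x^{4-d}\Big),\qquad\text{respectively}\qquad
 \frac{C_k}V\Big(\sum_{(s,t)\in E}(t-s)^{-d/2}+\br x^{4-d}\Big).
\]
\end{lemma}

\begin{proof}
Cut the walk also at $s$ and $t$, and let $j=t-s$. By \eqref{gauss} and \eqref{wrap}, the part between $s$ and $t$ contributes at most $C_k/V$ for a wrapping contact, and $C_kj^{-d/2}$ for an ordinary contact. The rest contributes at most $C_k(\mathfrak g_{n-j}(x)+V^{-1})$. There are $i+1$ pairs with $n-j=i$, so \eqref{wrap} gives the first bound. For the second, we also use $\mathfrak g_{n-j}(x)\le C/V$ when $j\le n/2$, and $j^{-d/2}\le C/V$ when $j>n/2$.
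\end{proof}

If $\ell/r^2\to\infty$ then, for fixed $\gamma,\gamma'$ of positive weight and uniformly in $y\in\T_r^d$,
\begin{equation}\label{mix}
 V\sum_uq_\ell^{\gamma,\gamma'}(y+ru)=A\psi(\gamma)\psi^*(\gamma')\ee(\ell,y)+o(1).
\end{equation}
Indeed, by \eqref{gauss}, the terms with $|y+ru|\notin[\varepsilon\sqrt\ell,\sqrt\ell/\varepsilon]$ are negligible as $\varepsilon\to0$. By Lemma~\ref{lem:bc}, the other terms form a Riemann sum for a Gaussian integral. When $r$ is odd, the parity condition holds for half of the $u$. When $r$ is even, it holds for all or none.

\subsection{The virial coefficient}

Sample an $n$-step walk on $\Z^d$ with probability proportional to $W$, and view its steps from a uniformly random time. Let $\nu$ be a subsequential limit as $n\to\infty$. This is a stationary law on two-sided sequences of steps. (The two-sided infinite self-avoiding walk is constructed in \cite{Mark}; a subsequential limit is enough here.) Let $\nu_m$ be the law of $m$ consecutive steps. Submultiplicativity and $\|q_n\|_1\to A$ give $\nu_m(B)\le AW(B)$. Moreover, for $m\ge R$,
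\begin{equation}\label{nu}
 \sum_{|B|=m}\big|\nu_m(B)-AW(B)\psi^*(B_-)\psi(B_+)\big|\le CR^{-1/2}.
\end{equation}
To see this, write a long walk as $\eta B\eta'$, and retain only $Q(\eta,B_-)Q(B_+,\eta')$ from the interaction between its three pieces. The omitted pairs straddle a junction and have $t-s>R$. By \eqref{gauss}, they change the total weight by at most $C\sum_{j>R}j^{1-d/2}$. Now sum over $\eta,\eta'$ using \eqref{psi}, and divide by $\|q_n\|_1$.

Let $B,B'$ be independent with law $\nu_m$, and set
\[
 N(y)=\#\{(s,t):B(s)=y+B'(t)\},\qquad X(y)=1-(1-\beta)^{N(y)},\qquad\Gamma(m)=\sum_{y\in\Z^d}\E X(y).
\]
By stationarity and the inequality $1-\prod_i(1-x_i)\le\sum_ix_i$, we have $\Gamma(m')\le\lceil m'/m\rceil^2\Gamma(m)$. Therefore
\begin{equation}\label{alpha}
 \alpha=\lim_{m\to\infty}\frac{\Gamma(m)}{2m^2}
\end{equation}
exists and is finite. We have $\sum_yN(y)=(m+1)^2$, and
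\[
 \E\sum_yN(y)^2\le Cm^2\sum_{i,j}(q_i*q_j)(0)\le Cm^2 .
\]
Since $X(y)\ge\beta\one\{N(y)>0\}$, the Cauchy--Schwarz inequality shows that $\alpha>0$.

\begin{lemma}\label{lem:virial}
Let $y$ be independent of $B,B'$ and uniform on $\T_r^d$ or, if $r$ is even, on one of its two parity classes. Then
\[
 \E\Big[1-\prod_u\big(1-X(y+ru)\big)\Big]=\frac{\Gamma(m)+O(m)}V+O\Big(\frac{m^4}{V^2}\Big).
\]
\end{lemma}

\begin{proof}
The expression in brackets differs from $\sum_uX(y+ru)$ by at most $\sum_{u\ne u'}N(y+ru)N(y+ru')$. The sum of this error over $y\in\T_r^d$ counts quadruples of times with $B(s)-B(s')-B'(t)+B'(t')\in r\Z^d\setminus\{0\}$. Its expectation is $O(m^4/V)$, by \eqref{gauss} and \eqref{wrap}.

It remains to see that even and odd $y$ each contribute $\frac12\Gamma(m)+O(m)$ to $\Gamma(m)$. Advance the time interval of $B'$ by one step in its two-sided walk. This preserves the law, reverses the parity of the starting point, and affects the intersection count for at most $2(m+1)$ translates.
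\end{proof}

\subsection{Proof of Theorem~\ref{thm:torus}}

\begin{proof}
We first prove \eqref{cTx}. Fix integers $p\ge2$ and $R\ge1$, and choose $\ell$ with $r^2\ll\ell\ll n$. We write
\[
 \omega=\eta_0B_1\eta_1B_2\cdots B_p\eta_p,
\]
where each \emph{block} $B_i$ has the same length $m\sim n/p$, and each \emph{buffer} $\eta_i$ has a fixed length in $[\ell,\ell+p]$. Let $y_i\in\T_r^d$ be the starting point of $B_i$. Let $1-X_{ij}$ be the torus interaction between $B_i$ and $B_j$, with a factor $1-\beta$ for each contact of either kind, and set $Y=\prod_{i<j}(1-X_{ij})$. Below, $o(1)$ refers to $r\to\infty$ with $p,R$ fixed, and the constants in $O(1/p)$ depend on $t_0$ but not on $p$ or $R$.

\emph{Step 1: only contacts between blocks matter.} We have $K^+=Y$ unless one of two events occurs. The first is a wrapping contact within a block or involving a buffer. The number of such pairs is at most $Cn^2/p+o(n^2)$. The second is an ordinary contact between different blocks. For these pairs, $\sum(t-s)^{-d/2}\le Cp\sum_{j\ge\ell}j^{1-d/2}=o(1)$. Lemma~\ref{lem:pairs} with $k=1$ gives
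\[
 Vq_n^\T(x)=V\sum_{\Delta\omega\equiv x}W(\omega)Y+O(1/p)+o(1).
\]

\emph{Step 2: the blocks decouple.} We replace $W(\omega)$ by the larger weight
\[
 \prod_{i=0}^pW(\eta_i)\prod_{i=1}^pW(B_i)\,Q(\eta_{i-1},(B_i)_-)\,Q((B_i)_+,\eta_i).
\]
The two weights agree unless there is an ordinary contact which straddles a junction and has $t-s>R$. By Lemma~\ref{lem:pairs} with $k=2p+1$, the resulting error in $Vq_n^\T(x)$ is at most $C_pR^{-1/2}+o(1)$.

Now fix all $B_i$ and $y_i$, which determine $Y$, and sum over the $p+1$ buffers using \eqref{mix}. Each block acquires the weight $AW(B_i)\psi^*((B_i)_-)\psi((B_i)_+)$, and one factor $A$ is left over. By \eqref{nu}, we may replace this weight by $\nu_m(B_i)$. For even $r$, the product of the parity factors is $2^p\ee(n,x)$ times the indicator that each $y_i$ has the parity of its starting time. We conclude that
\begin{equation}\label{dec}
 Vq_n^\T(x)=A\,\ee(n,x)\,\E Y+O(1/p)+O_p(R^{-1/2})+o(1).
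\end{equation}
Under $\E$, all $B_i$ and $y_i$ are independent, $B_i$ has law $\nu_m$, and $y_i$ is uniform on the torus or on its parity class.

\emph{Step 3: Poisson approximation.} We use the usual two-moment argument (cf.\ \cite{AGG}). Given $(B_i,y_i)$, the variables $X_{ij}$ with $j\ne i$ are independent, with means at most $2(m+1)^2/V\le Cp^{-2}$. Thus $\E X_eX_{e'}\le Cp^{-4}$ for distinct pairs $e,e'$ which share an index.

Order the pairs, and let $Y_e=\prod_{e'<e}(1-X_{e'})$. If we delete the at most $2p$ factors which share an index with $e$, the product becomes independent of $X_e$. Hence $|\E X_eY_e-\E X_e\,\E Y_e|\le Cp^{-3}$. Summing these errors over $e$ gives
\[
 \E Y=\prod_e(1-\E X_e)+O(1/p)=\exp\Big[-\sum_e\E X_e\Big]+O(1/p).
\]
By Lemma~\ref{lem:virial} and \eqref{alpha}, $\sum_e\E X_e=\alpha n^2/V+O(1/p)+o(1)$. We insert this in \eqref{dec}, and let $r$, $R$ and $p$ tend to infinity in that order. This proves \eqref{cTx}.

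For $n\ge r^2\log r$, \eqref{cT} follows by summing \eqref{cTx} over $x$ and using $q_n^\T(x)\le C/V$ for the bounded $x$. For smaller $n$, \eqref{gauss} and \eqref{wrap} give $0\le\|q_n\|_1-\|q_n^\T\|_1\le Cn^2/V=o(1)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:plateau}}

\begin{proof}
Suppose that $s\le S$ with $S\ge0$, and set $L=V^{1/2}/(1+|s|)$. Then $r^2\ll L\le V^{1/2}$ and $V^{1/2}f(s)\asymp L$. We divide the sums
\[
 \chi^\T(z)=\sum_ne^{sn/\sqrt V}\|q_n^\T\|_1,\qquad G_z^\T(x)=\sum_ne^{sn/\sqrt V}q_n^\T(x)
\]
into three ranges, depending on a small $\varepsilon>0$.

\emph{Long walks: $n>L/\varepsilon$.} Choose $t_0$ so large that $2Ae^{-\alpha t_0^2}\le e^{-(2S+1)t_0}$. We apply \eqref{cT} at length $\lfloor t_0V^{1/2}\rfloor$ and use submultiplicativity on the torus. For large $r$ and all $n$, this gives $\|q_n^\T\|_1\le Ce^{-(2S+1)n/\sqrt V}$, and hence $e^{sn/\sqrt V}\|q_n^\T\|_1\le Ce^{-n/L}$. Also, $q_n^\T(x)\le CV^{-1}\|q_{n-r^2}^\T\|_1$. The long walks therefore contribute $O(Le^{-1/\varepsilon})$ to $\chi^\T(z)$, and $O(Le^{-1/\varepsilon}/V)$ to $G_z^\T(x)$.

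\emph{Intermediate walks: $\varepsilon L\le n\le L/\varepsilon$.} By \eqref{cT} and a Riemann sum approximation, their contribution to $\chi^\T(z)$ is $V^{1/2}f(s)+O(\varepsilon L)+o(L)$. If $|x|\to\infty$, then \eqref{cTx} shows that their contribution to $G_z^\T(x)$ is $V^{-1}$ times an expression of the same form, since $\ee(n,x)$ has average $1$ over consecutive $n$. If $x$ is bounded, then this contribution and $V^{-1/2}f(s)$ both tend to zero, while $G(x)$ is bounded below.

\emph{Short walks: $n<\varepsilon L$.} Here $e^{sn/\sqrt V}=1+O(\varepsilon)$, and the contribution to $\chi^\T(z)$ is $O(\varepsilon L)$. By \eqref{wrap}, lifts which end at $x+ru$ with $u\ne0$ contribute $O(\varepsilon L/V)$ to $G_z^\T(x)$. Lifts which end at $x$ contribute at most $(1+O(\varepsilon))G(x)$.

For a matching lower bound, fix a large $D$ and keep only the lifts which end at $x$, have length at most $Dr^2$, and have no wrapping contact. The length restriction removes weight at most $C(Dr^2)^{1-d/2}$. Since $|x-ru|\ge r/2$ for $u\ne0$, the exclusion of wrapping contacts removes at most
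\[
 \sum_{u\ne0}\ \sum_{j\le Dr^2}q_j(ru)\,(G*G)(x-ru)\le C\,\frac{Dr^2}V\,r^{4-d}.
\]
Since $G(x)\ge cr^{2-d}$, the weight that remains is $G(x)[1-O(D^{1-d/2})-o(1)]$.

We add the three contributions, let $r\to\infty$, and then let $D\to\infty$ and $\varepsilon\to0$. The conclusion holds along every sequence of points $x$ that is bounded or tends to infinity, and hence it holds uniformly in $x$.
\end{proof}

\end{document}
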